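# A positivity theorem for Macdonald polynomials of arbitrary root systems

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $R$ be the root system of a simple complex Lie algebra $\mathfrak g$ of rank $r$, with Weyl group $W$. Attached to $R$ are two families of Laurent polynomials with coefficients in $\mathbb Q(q,t)$ ([M2], [M3], [C1], [C2]). The symmetric Macdonald polynomials $P_\lambda$ are indexed by dominant integral weights, and the nonsymmetric ones $E_\eta$ by all integral weights. Writing $(x)_\infty=\prod_{k\ge0}(1-xq^k)$, they are orthogonal on the maximal torus for the respective weight functions
$$\Delta=\prod_{\alpha\in R}\frac{(e^\alpha)_\infty}{(te^\alpha)_\infty},\qquad
\Delta'=\prod_{\alpha>0}\frac{(e^\alpha)_\infty(qe^{-\alpha})_\infty}{(te^\alpha)_\infty(qte^{-\alpha})_\infty}.$$

In type A there is also a second, combinatorial, scalar product. Sahi [Sa] extended it to the nonsymmetric Jack polynomials, and remarked that no counterpart was known for other Weyl groups. Macdonald's positivity conjecture belongs to this second product. It says that the integral form of $P_\lambda$ becomes Schur positive under the substitution $p_k\mapsto p_k/(1-t^k)$ ([M1], VI.8). It was proved by Haiman [Ha]; see [Gr] for a recent approach through Cherednik algebras. For general $R$ the substitution has no meaning, and the classical positivity theorems concern the specializations $q=0$ and $t=0$.

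We prove a positivity theorem in both parameters, for every $R$ and for both families, using only the first scalar product.

Let $\rho$ be half the sum of the positive roots, and let $\chi_\mu$ be the irreducible characters of $\mathfrak g$. For dominant $\lambda$ and $\alpha>0$ put $y_\alpha=q^{\langle\lambda,\alpha^\vee\rangle}t^{\langle\rho,\alpha^\vee\rangle}$, and define power series $K_{\mu\lambda}(q,t)$ by
$$H_\lambda:=P_\lambda\prod_{\alpha>0}\frac{(ty_\alpha)_\infty}{(y_\alpha)_\infty\,(te^\alpha)_\infty\,(te^{-\alpha})_\infty}=\sum_\mu K_{\mu\lambda}(q,t)\,\chi_\mu .$$

**1.1. Theorem.** *The coefficients of $K_{\mu\lambda}(q,t)$ are nonnegative integers.*

For an integral weight $\eta$, let $w$ be the shortest element of $W$ such that $w\eta$ is antidominant. For $\alpha>0$ put
$$y_\alpha=q^{m_\alpha}t^{\langle\rho,\alpha^\vee\rangle},\qquad
m_\alpha=\begin{cases}1-\langle w\eta,\alpha^\vee\rangle&\text{if }w^{-1}\alpha>0,\\ -\langle w\eta,\alpha^\vee\rangle&\text{if }w^{-1}\alpha<0,\end{cases}$$
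and define
$$G_\eta:=E_\eta\prod_{\alpha>0}\frac{(ty_\alpha)_\infty}{(y_\alpha)_\infty\,(te^\alpha)_\infty\,(qte^{-\alpha})_\infty}.$$

**1.2. Theorem.** *The coefficient of each $q^ke^\gamma$ in $G_\eta$ is a polynomial in $t$ with nonnegative integer coefficients.*

The known cases of Theorem 1.1 explain the normalization.

* At $q=0$, the formula for Hall–Littlewood polynomials as a sum over $W$ shows that $K_{\mu\lambda}(0,t)$ is Lusztig's $t$-analog of the multiplicity of the weight $\lambda$ in $\chi_\mu$. Its positivity is due to Lusztig [Lu] and Kato [Ka].
* At $t=0$ we get $H_\lambda=P_\lambda(q,0)$, the graded character of a local Weyl module [CI].
* At $t=q$ we get the character of an irreducible module for the affine Lie algebra at the critical level ([FG2], [AM]).
* For $\lambda=0$ we get the character of the functions on the arc space of the nilpotent cone [EF].

For example, for $\mathfrak{sl}_2$ we have $P_2=\chi_2+\frac{q-t}{1-qt}\chi_0$, while
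$$H_2=\chi_2+q\chi_0+\frac t{1-q}\big(\chi_4+(q+q^2)\chi_2+q^2\chi_0\big)+O(t^2).$$

By the evaluation formulas, $H_\lambda/H_0$ and $G_\eta/G_0$ are, up to powers of $t$, the polynomials $P_\lambda$ and $E_\eta$ divided by their principal specializations. In the Jack limit the second ratio becomes the polynomial $F_\eta/e_\eta$ of [Sa], up to the ordering of the variables.

In type A the series $K_{\mu\lambda}$ agree with Macdonald's $q,t$-Kostka polynomials when $q=0$ or $t=0$, but not in general, and Theorem 1.1 does not include Haiman's theorem. We also treat only the weight functions displayed above, in which $q$ and $t$ do not depend on the length of the root.

Both theorems follow from a realization of the Macdonald polynomials in the representation theory of the affine Lie algebra $\hat{\mathfrak g}$. Let $L_\lambda$ be the irreducible module of critical level with highest weight $\lambda$. Let $L_{\eta,\varepsilon}$ be the irreducible module of critical level attached in §2 to a small perturbation of $\eta+\rho$. Each carries a contravariant Hermitian form $(\,,)$, which is indefinite. Their characters record the degree by the variable $q$.

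**1.3. Theorem.** *Let $L$ be $L_\lambda$ or $L_{\eta,\varepsilon}$. There is a decomposition $L=\bigoplus_{p\ge0}L^p$ into graded submodules for $\mathfrak g$, respectively for its Cartan subalgebra, with the following properties.*

1. *The $L^p$ are mutually orthogonal, and $(-1)^p(\,,)$ is positive definite on $L^p$.*
2. *$\hat{\mathfrak g}L^p\subset L^{p-1}+L^p+L^{p+1}$.*
3. *$\sum_p(t/q)^p\operatorname{ch}L_\lambda^p=H_\lambda$ and $\sum_pt^p\operatorname{ch}L^p_{\eta,\varepsilon}=G_\eta$.*

In particular the signature characters of the two forms are $H_\lambda(q,-q)$ and $G_\eta(q,-1)$.

In type A, Macdonald polynomials were realized as vector-valued traces in [EK] and as Euler characteristics in [BFS]. For general $R$ there is a conjecture in [BFS], and there are homological interpretations in [FGT] and [Kh]; these involve alternating sums. Up to a scalar, $H_\lambda$ is the wave function in the formula of [GRRY] for the index of certain supersymmetric field theories. Its relation to critical level characters at $t=q$ was observed in [BPRR]. We deduce the positivity of that formula in genus zero in Corollary 5.1.

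Properties (1) and (2) have the form conjectured by Schmid and Vilonen for representations of real groups ([SV], [DV]). For vertex algebras a similar structure is postulated in [ABLR], and Kähler identities are derived from it in [BG]. We construct the decomposition directly and do not use Hodge modules.

The proof has three steps. In §3 we build the $L^p$ one degree at a time from Kostant's formula for the Laplacian in Lie algebra homology. The boundary operator then splits into two differentials, and the sign of the Laplacian decides which of them is exact. These two vanishing statements are the triangularity and the orthogonality of a Macdonald polynomial, so they give (3) up to a scalar series. In §4 we show that the homology of $L$ is an exterior algebra compatibly with the new grading. In §5 this lets us read off the scalar from the Macdonald–Cherednik norm formula.

## 2. Preliminaries

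We first fix notation that covers both families, and then state the three known results that we use.

Let $\mathfrak h$ be the Cartan subalgebra of $\mathfrak g$, let $\mathfrak n$ be the sum of the positive root spaces, and let $Q$ be the root lattice. Normalize the invariant form so that long roots have squared length $2$. Let
$$\hat{\mathfrak g}=\mathfrak g[\zeta^{\pm1}]\oplus\mathbb C\mathbf k\oplus\mathbb CD,\qquad D=-\zeta\,d/d\zeta .$$
The compact form of $\mathfrak g$ gives an antilinear anti-involution $\dagger$ of $\hat{\mathfrak g}$, which fixes $\mathbf k$ and $D$ and satisfies $(x\zeta^m)^\dagger=x^\dagger\zeta^{-m}$.

We use two decompositions $\hat{\mathfrak g}=\mathfrak u\oplus\mathfrak l\oplus\mathfrak u^\dagger$, with the following data. Here $\varepsilon>0$ is sufficiently small, depending on $\eta$.

| | symmetric case | nonsymmetric case |
|---|---|---|
| $\mathfrak l$ | $\mathfrak g+\mathbb C\mathbf k+\mathbb CD$ | $\mathfrak h+\mathbb C\mathbf k+\mathbb CD$ |
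| $\mathfrak u$ | $\zeta^{-1}\mathfrak g[\zeta^{-1}]$ | $\mathfrak n+\zeta^{-1}\mathfrak g[\zeta^{-1}]$ |
| $\nu,\ \mathcal P$ | $\lambda,\ P_\lambda$ | $\eta,\ E_\eta$ |
| labels $\gamma$ | dominant weights in $\lambda+Q$ | all weights in $\eta+Q$ |
| $V_\gamma$ | irreducible of highest weight $\gamma$ | the line of weight $\gamma+(1-\varepsilon)\rho$ |
| $X_\gamma$ | $\chi_\gamma$ | $e^\gamma$ |
| $\sigma$ | $\rho$ | $-\varepsilon\rho$ |
| $z$ | $t/q$ | $t$ |

Let $V_{\gamma,k}$ be $V_\gamma$ regarded as an $\mathfrak l$-module on which $D$ acts by $k$ and $\mathbf k$ acts by minus the dual Coxeter number. We record its character as $q^kX_\gamma$. Put $V=V_{\nu,0}$, let $\mathfrak u^\dagger$ act on it by zero, and let
$$M=U(\hat{\mathfrak g})\otimes_{U(\mathfrak l+\mathfrak u^\dagger)}V .$$
The module $L$ of Theorem 1.3 is the irreducible quotient of $M$. It has a nondegenerate Hermitian form with $(xv,v')=(v,x^\dagger v')$ which is positive definite on $V$.

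The homogeneous grading in the symmetric case, and the principal grading in the nonsymmetric case, put $\mathfrak l$ in degree zero and $\mathfrak u$ in positive degrees. We call this degree the *depth*, and give $V$ depth zero. Each depth is finite dimensional in $M$, and the depth of a copy of $V_{\gamma,k}$ is determined by $(\gamma,k)$.

Define
$$\ell(\gamma)=\tfrac12\big(|\nu+\sigma|^2-|\gamma+\sigma|^2\big),\qquad \Sigma=\{\gamma\mid\ell(\gamma)>0\}.$$
The set $\Sigma$ is finite. Also put $\Pi(x)=\sum_i(-x)^i\operatorname{ch}\Lambda^i\mathfrak u$. In the two cases
$$\Pi(z)=(zq)_\infty^r\prod_{\alpha\in R}(te^\alpha)_\infty
\qquad\text{and}\qquad
\Pi(z)=(zq)_\infty^r\prod_{\alpha>0}(te^\alpha)_\infty(qte^{-\alpha})_\infty .$$
We write $[f]_\gamma$ for the coefficient of $X_\gamma$ in $f\,\Pi(1)/\Pi(z)$. This is $(q)^r_\infty/(zq)^r_\infty$ times Macdonald's scalar product of $f$ and $X_\gamma$, that is, times the constant term of $|W|^{-1}f\overline{\chi_\gamma}\Delta$, respectively of $fe^{-\gamma}\Delta'$.

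**2.1. Proposition.**

1. *$\mathcal P-X_\nu$ is a combination of the $X_\gamma$ with $\gamma\in\Sigma$, and $[\mathcal P]_\gamma=0$ for $\gamma\in\Sigma$.*
2. *The matrix $([X_\gamma]_{\gamma'})_{\gamma,\gamma'\in\Sigma}$ is invertible over $\mathbb Z[z][[q]]$.*
3. *We have*
$$[\mathcal P]_\nu=\frac{(q)_\infty^r}{(zq)_\infty^r}\prod_{\alpha>0}\frac{(y_\alpha)_\infty\,(ty_\alpha/z)_\infty}{(ty_\alpha)_\infty\,(y_\alpha/z)_\infty}.$$

*Proof:* The Macdonald polynomials are mutually orthogonal, and they are unitriangular in the $X_\gamma$ for a partial order $\prec$ [M2]. Hence $[\mathcal P]_\gamma=0$ unless $\gamma\succeq\nu$. In the symmetric case $\prec$ is dominance. In the nonsymmetric case one first compares the dominant representatives of the $W$-orbits, and within an orbit one uses the reverse of dominance. In both cases $\Sigma$ contains every $\gamma\prec\nu$ and no $\gamma\succeq\nu$; in the second case this uses that $\varepsilon$ is small. This proves (1).

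The matrix in (2) is unitriangular modulo $q$. Part (3) is the norm formula ([C1], [C2], [M2], [M3] Ch. 5). ∎

By (1) and (2), the coefficients of $\mathcal P$ lie in $\mathbb Z[z][[q]]$. In the symmetric case the same argument places them in the subring $\mathbb Z[[q,t]]$. So the expansions in §1 are well defined.

The invariant form and $\dagger$ give a positive definite Hermitian form on $\mathfrak u$, and hence on $\Lambda\mathfrak u$. Let $\{x_j\}$ be an orthonormal basis of $\mathfrak u$ consisting of root vectors. Let $\epsilon_j$ be exterior multiplication by $x_j$, and let $\iota_j$ be its adjoint. For a subquotient $N$ of $M$, the homology $H_\bullet(\mathfrak u,N)$ is computed by $N\otimes\Lambda\mathfrak u$ with the differential
$$d=\sum_jx_j\otimes\iota_j+1\otimes\partial ,$$
where $\partial$ is the suitably signed boundary operator of $\Lambda\mathfrak u$. Put
$$\delta=\sum_jx_j^\dagger\otimes\epsilon_j+1\otimes\partial^* .$$
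Then $d^2=\delta^2=0$, and both operators commute with $\mathfrak l$. For $N=L$ they are adjoint with respect to the product form, which we again denote by $(\,,)$.

By the *component* of type $(\gamma,k)$ we mean the finite dimensional complex
$$C^i=\operatorname{Hom}_{\mathfrak l}(V_{\gamma,k},\,N\otimes\Lambda^i\mathfrak u).$$

**2.2. Proposition.** *On the component of type $(\gamma,k)$ we have $d\delta+\delta d=\ell(\gamma)$.*

*Proof:* Let $\hat\rho$ be the affine Weyl vector, and let $\Omega\in U(\mathfrak l)$ be the Casimir element that acts by $|\Gamma+\hat\rho|^2$ on the $\mathfrak l$-module of highest weight $\Gamma$. For an integrable module of highest weight $\Gamma_0$, Kostant's formula ([Ko], [Ku] §3.4) states that
$$d\delta+\delta d=\tfrac12(|\Gamma_0+\hat\rho|^2-\Omega).$$
For a Verma module, the matrix entries of both sides at a fixed distance from the highest weight are polynomials in $\Gamma_0$. When $\Gamma_0$ is sufficiently dominant they are the entries for the integrable quotient. So the formula holds for all Verma modules and their subquotients.

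At the critical level $\Gamma+\hat\rho$ has level zero, so its length is that of its finite part. For $V_{\gamma,k}$ the finite part is $\gamma+\sigma$. (In the nonsymmetric case $\mathfrak u^\dagger$ contains the negative root spaces of $\mathfrak g$, so the finite part of $\hat\rho$ is $-\rho$.) ∎

Finally, let $Z$ be the algebra of endomorphisms of $M$ that commute with $\mathfrak g[\zeta^{\pm1}]\oplus\mathbb C\mathbf k$. It is graded by $D$.

**2.3. Proposition.** *$Z$ is a polynomial ring on homogeneous generators of positive degree, finitely many in each degree. The module $M$ is free over $Z$, and $M/Z_+M=L$.*

In the symmetric case this is due to Frenkel and Gaitsgory ([FG1], [FG2]; see also [AM]), and $Z$ is the ring of functions on an affine space of opers without monodromy. In the nonsymmetric case $M$ is a Verma module whose highest weight pairs nonintegrally with every real coroot. The statement is then the theorem of Feigin and Frenkel on Verma modules at the critical level, together with the Kac–Kazhdan character formula ([Fr] §§6.4, 9.5; see also [AF]).

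## 3. The positive scalar product

We begin with the decomposition of $L$.

**3.1. Proposition.** *There is an orthogonal decomposition $L=\bigoplus_{p\ge0}L^p$ into $\mathfrak l$-submodules such that $V\subset L^0$, the form $(-1)^p(\,,)$ is positive definite on $L^p$, and*
$$\mathfrak uL^p\subset L^p+L^{p+1},\qquad \mathfrak u^\dagger L^p\subset L^p+L^{p-1}.$$

*Proof:* We call $p$ the *index*. The second inclusion follows from the first by taking adjoints. We use induction on the depth, starting with $V$.

Let $C$ be a component of $L\otimes\Lambda\mathfrak u$ of type $(\gamma,k)$ and of positive depth, and write $\ell=\ell(\gamma)$. For $i\ge1$ the space $C^i$ involves only smaller depths of $L$. So it is already graded by the index, where $\Lambda\mathfrak u$ has index zero, and it carries the positive definite product $\langle\,,\rangle=(-1)^p(\,,)$. We must find an orthogonal grading of $C^0$ with the prescribed signs, such that $d:C^1\to C^0$ raises the index by $0$ or $1$.

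On $C^i$ with $i\ge2$ we have $d=a+b$, where $a$ preserves the index and $b$ raises it by one. Let $*$ denote the adjoint for $\langle\,,\rangle$. Then $\delta=a^*-b^*$ on $C^i$ for $i\ge1$. Write $\{\,,\}$ for the anticommutator. Separating $d^2=0$ and Proposition 2.2 into homogeneous parts gives
$$a^2=b^2=\{a,b\}=0\tag{1}$$
on $C^i$ for $i\ge3$, and
$$\{a,a^*\}-\{b,b^*\}=\ell,\qquad\{a,b^*\}=\{b,a^*\}=0\tag{2}$$
on $C^i$ for $i\ge2$.

We now split $\bigoplus_{i\ge1}C^i$ into small blocks. Take the largest $i$ with $C^i\ne0$, and suppose $i\ge2$. Choose a unit eigenvector $v\in C^i$ of $a^*a$ which has a definite index. Since $a^*v=b^*v=0$, relation (2) gives
$$a^*av=mv,\qquad b^*bv=m'v,\qquad a^*bv=b^*av=0,$$
where $m,m'\ge0$ and $m-m'=\ell$. The *block* of $v$ is the span of $v,av,bv$, together with $abv$ if $i\ge3$. In the latter case (1) and (2) give
$$a^*abv=-a^*bav=ba^*av=m\,bv,\qquad b^*abv=-ab^*bv=-m'\,av .$$
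So the block is graded, and it is stable under $a,b,a^*,b^*$ wherever these are defined. The same holds for its orthogonal complement, to which we apply the same procedure.

Eventually what remains lies in $C^1$ and is killed by $a^*$ and $b^*$. We split it into orthogonal lines of definite index, and call these blocks too. Distinct blocks are orthogonal for both forms.

Since $L=V+\mathfrak uL$, we have $C^0=dC^1$. On $C^1$ the operator $\delta d=\ell-d\delta$ preserves each block. Hence the images in $C^0$ of distinct blocks are orthogonal for $(\,,)$. Consider the block of a unit vector $v\in C^i$ of index $p$.

*Suppose $i\ge3$.* The block meets $C^1$ at most in the span of $abv=d(bv)$, and this vector is killed by $d$.

*Suppose $i=2$.* The block meets $C^1$ in the span of $av$ and $bv$, and $d(av+bv)=0$. If $mm'=0$, then one of these two vectors vanishes and the image is zero. Otherwise the image is spanned by $v_0=d(bv)=-d(av)$. Since $\delta bv=-m'v$, we have
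$$(v_0,v_0)=\ell\,(bv,bv)-(\delta bv,\delta bv)=(-1)^{p+1}(\ell m'+m'^2)=(-1)^{p+1}mm'.$$
We give $v_0$ the index $p+1$. As $av$ and $bv$ have indices $p$ and $p+1$, the condition on $d$ holds.

*Suppose $i=1$.* Then $\delta dv=\ell v$, so $(dv,dv)=(-1)^p\ell$. We give $dv$ the index $p$ if $\ell>0$, and the index $p+1$ if $\ell<0$. If $\ell=0$, then $dv$ is orthogonal to $dC^1=C^0$, so it vanishes because the form is nondegenerate.

The vectors to which we have assigned an index form an orthogonal basis of $C^0$, and they define the required grading. ∎

Thus $L$ has a positive definite scalar product $\langle\,,\rangle$. The splitting $d=a+b$, $\delta=a^*-b^*$ and the relations (1) and (2) now hold in all degrees of every component. Let $\mathcal H(C)$ be the common kernel of $a,b,a^*,b^*$ in $C$. It is graded by $i$ and by the index.

**3.2. Lemma.** *Let $C$ be a component of $L\otimes\Lambda\mathfrak u$ of type $(\gamma,k)$.*

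1. *If $\ell(\gamma)>0$, then $a$ and $a^*$ are exact. If $\ell(\gamma)<0$, then $b$ and $b^*$ are exact.*
2. *If $\ell(\gamma)=0$, then each of $a,b,a^*,b^*$ has homology $\mathcal H(C)$.*
3. *In all cases, orthogonal projection of cycles identifies the homology of $d$ with $\mathcal H(C)$.*

*Proof:* The homology of a differential on a finite dimensional Hilbert space, and that of its adjoint, is the kernel of its Laplacian. By (2), the positive semidefinite operators $\{a,a^*\}$ and $\{b,b^*\}$ differ by $\ell(\gamma)$, and their sum is $\{d,d^*\}$. ∎

## 4. The extension lemmas

Let $\mathcal H^i$ be the direct sum of the spaces $\mathcal H(C)\cap C^i$ over all components $C$ of $L\otimes\Lambda\mathfrak u$. In this section we express its two gradings, by $D$ and by the index, in terms of those of $\mathcal H^1$.

Let $Y$ be a finite dimensional graded $Z$-module. By Proposition 2.3, tensoring a free resolution of $Y$ with $M$ gives a resolution of $M\otimes_ZY$ by free $U(\mathfrak u)$-modules. Since $Z_+$ acts by zero on $M/\mathfrak uM=V$, we obtain isomorphisms
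$$H_i(\mathfrak u,M\otimes_ZY)\cong V\otimes\operatorname{Tor}_i^Z(\mathbb C,Y),$$
compatible with connecting homomorphisms. Take $Y=\mathbb C$ and put $T=Z_+/Z_+^2$. By Lemma 3.2,
$$\mathcal H(C)=0\ \text{ unless }\gamma=\nu,\qquad\text{and}\qquad\mathcal H^i\cong\Lambda^iT.\tag{3}$$
This isomorphism respects $D$. We have to show that it also respects the index, where $T=\mathcal H^1$.

Let $\xi$ be a nonzero linear form on $T$ which is supported in a single $D$-degree and a single index $n$. It defines a two dimensional quotient $Y$ of $Z$, and hence an exact sequence
$$0\to L'\to\tilde L\to L\to0,\qquad \tilde L=M\otimes_ZY .$$
Here $L'$ is a copy of $L$ with $D$ shifted, and we give it the same decomposition $L'=\bigoplus L'^j$. Since $\ell(\gamma)$ does not depend on $k$, Lemma 3.2 applies to $L'$ unchanged. The Koszul resolution shows that the connecting homomorphism $\mathcal H^i\to\mathcal H^{i-1}$ is, up to sign, the contraction $\iota_\xi$ of $\Lambda T$.

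For $s=1$ and $s=0$ we define increasing filtrations of $L$ and $L'$ as follows:
$$\begin{aligned}
s=1:&\qquad F_pL=\bigoplus_{j\le p}L^j, &\qquad F_pL'&=\bigoplus_{j\le p-n-1}L'^j;\\
s=0:&\qquad F_pL=\bigoplus_{j\ge-p}L^j, &\qquad F_pL'&=\bigoplus_{j\ge-p-n}L'^j.
\end{aligned}$$
On both modules
$$\mathfrak uF_p\subset F_{p+s},\qquad\mathfrak u^\dagger F_p\subset F_{p+1-s}.\tag{4}$$
The shifts on $L'$ are chosen so that $\iota_\xi$ maps $F_p\mathcal H^1$ onto the part $F_{p+s}$ of the line $\mathcal H^0$ belonging to $L'$, for every $p$.

**4.1. Lemma.** *For each $s$ there is a filtration of $\tilde L$ by $\mathfrak l$-submodules which satisfies (4) and induces the given filtrations on $L'$ and $L$.*

*Proof:* We use induction on the depth. In depth zero $\tilde L=L$. Fix a type $(\gamma,k)$ of positive depth, write $\ell=\ell(\gamma)$, and let
$$0\to C'\to\tilde C\to C\to0$$
be the corresponding components. The spaces $\tilde C^i$ with $i\ge1$ are already filtered, and between them $d$ raises the filtration by at most $s$ and $\delta$ by at most $1-s$. We must extend this to $\tilde C^0$. By Proposition 2.2,
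$$\delta d\,F_p\tilde C^1=(\ell-d\delta)F_p\tilde C^1\subset F_{p+1}\tilde C^1.\tag{5}$$

On $C$ and $C'$, the leading terms $(\operatorname{gr}d,\operatorname{gr}\delta)$ are $(b,a^*)$ if $s=1$, and $(a,-b^*)$ if $s=0$. By Lemma 3.2, if $\ell\ne0$ then one of the two leading terms is exact on both $C$ and $C'$. We use the usual consequence of this: if the leading term of a differential is exact, then every cycle is the boundary of an element of the expected filtration degree.

*Case 1: $\ell\neq0$ and $\operatorname{gr}\delta$ is exact.* Define
$$F_p\tilde C^0=\{v\mid\delta v\in F_{p+1-s}\tilde C^1\}.$$
The condition on $\delta$ holds by definition, and the condition on $d$ follows from (5). Since $\operatorname{gr}\delta$ is injective on $C^0$ and $C'^0$, their filtrations are given by the same formula. So we induce the correct filtration on $C'^0$, and $F_p\tilde C^0$ maps into $F_pC^0$.

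To see that this map is onto, let $v\in F_pC^0$, and lift $\delta v$ to $x\in F_{p+1-s}\tilde C^1$. Then $\delta x$ is a $\delta$-cycle of $C'$, so it equals $\delta x'$ for some $x'\in F_{p+1-s}C'^1$. Put $\tilde v=\ell^{-1}d(x-x')$. Then $\delta\tilde v=x-x'$, so $\tilde v\in F_p\tilde C^0$. Its image in $C^0$ is $\ell^{-1}d\delta v=v$.

*Case 2: $\ell=0$, or $\operatorname{gr}d$ is exact.* Since $\tilde L$ is a quotient of $M$, we have $\tilde C^0=d\tilde C^1$. Define
$$F_{p+s}\tilde C^0=d\,F_p\tilde C^1 .$$
The condition on $d$ holds by definition, and the condition on $\delta$ follows from (5). In positive depth $\mathcal H(C)\cap C^0=0$, so by Lemma 3.2 the map $\operatorname{gr}d:C^1\to C^0$ is onto. Hence we induce the correct filtration on $C^0$. It remains to prove
$$C'^0\cap d\,F_p\tilde C^1=F_{p+s}C'^0.\tag{6}$$

Suppose first that $(\gamma,k)$ is the type of the generating copy of $V$ in $L'$. Then $C'^1=0$ and $\tilde C^1=C^1$. The left side of (6) is the image, under the connecting homomorphism, of the cycles in $F_pC^1$. Orthogonal projection preserves the index, so this image is $\iota_\xi F_p\mathcal H^1$. Thus (6) holds by the choice of the shifts.

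For any other type we have $\mathcal H(C')\cap C'^0=0$. So $\operatorname{gr}d:C'^1\to C'^0$ is onto, which gives the inclusion $\supset$ in (6). For the reverse inclusion, let $x\in F_p\tilde C^1$ satisfy $dx\in C'^0$.

If $\ell=0$, then $\operatorname{gr}\delta$ is injective on $C'^0$. By (5) we have $\delta dx\in F_{p+1}C'^1$, and therefore $dx\in F_{p+s}C'^0$.

If $\operatorname{gr}d$ is exact, then the image of $x$ in $C^1$, being a cycle, is the boundary of an element of $F_{p-s}C^2$. Lift that element to $x_2\in F_{p-s}\tilde C^2$. Then $x-dx_2\in F_pC'^1$, and $dx=d(x-dx_2)\in F_{p+s}C'^0$. ∎

**4.2. Lemma.** *The spaces $\mathcal H^i$ and $\Lambda^i\mathcal H^1$ are isomorphic as spaces graded by $D$ and by the index.*

*Proof:* Let $\xi$ be as above. An element of $F_p\mathcal H^i$ lifts to the part $F_p$ of the complex of $\tilde L$. By Lemma 4.1, the boundary of the lift lies in the part $F_{p+s}$ of the complex of $L'$. So does its orthogonal projection to $\mathcal H^{i-1}$.

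For $s=1$ this says that $\iota_\xi$ takes index $j$ to indices $\le j-n$. For $s=0$ it says that $\iota_\xi$ takes index $j$ to indices $\ge j-n$. So $\iota_\xi$ lowers the index by exactly $n$ on every $\mathcal H^i$.

Now choose a basis of $\mathcal H^1$ which is homogeneous for both gradings, and let $\xi_1,\xi_2,\dots$ be the coordinate forms. By (3), the maps
$$\iota_{\xi_{j_1}}\cdots\iota_{\xi_{j_i}}:\mathcal H^i\to\mathcal H^0=\mathbb C\qquad(j_1<\dots<j_i)$$
are the coordinate forms of a basis of $\mathcal H^i$. Each is homogeneous, and its two degrees are the sums of those of its factors. ∎

## 5. The explicit formulas

For $f=\sum f_{kp}\,q^kz^p$ in $q\,\mathbb Z[z^{\pm1}][[q]]$, put
$$\operatorname{Exp}f=\prod_{k,p}(1-q^kz^p)^{-f_{kp}}.$$
This map is injective and takes sums to products. For a monomial $x$ divisible by $q$ we have $(x)_\infty=\operatorname{Exp}\big(-x/(1-q)\big)$.

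*Proof:* (of Theorem 1.3) Parts (1) and (2) follow from Proposition 3.1. Put $\Theta=\sum_pz^p\operatorname{ch}L^p$.

Let $C$ be the component of type $(\gamma,k)$, and let $C^{i,p}$ be the part of $C^i$ of index $p$. The coefficients of $q^kX_\gamma$ in $\Theta\,\Pi(1)$ and in $\Theta\,\Pi(z)$ are, respectively,
$$\sum_{i,p}(-1)^iz^p\dim C^{i,p}\qquad\text{and}\qquad\sum_{i,p}(-1)^iz^{p+i}\dim C^{i,p}.$$
The differential $a$ preserves $p$, and the differential $b$ preserves $p+i$. So the first sum can be computed on the homology of $a$, and the second on the homology of $b$.

Let $B\in q\,\mathbb N[z][[q]]$ be the Hilbert series of $\mathcal H^1$, where $q$ records $D$ and $z$ records the index. Lemma 3.2, formula (3) and Lemma 4.2 give the following two statements.

(i) $\Theta\,\Pi(z)$ is the sum of $\operatorname{Exp}(-zB)\,X_\nu$ and a combination of the $X_\gamma$ with $\gamma\in\Sigma$.

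(ii) In $\Theta\,\Pi(1)$, the coefficient of $X_\gamma$ vanishes for $\gamma\in\Sigma$, and the coefficient of $X_\nu$ is $\operatorname{Exp}(-B)$.

The coefficients in (ii) are the series $[\Theta\,\Pi(z)]_\gamma$. So by Proposition 2.1 (1), the difference $f=\Theta\,\Pi(z)-\operatorname{Exp}(-zB)\,\mathcal P$ is a combination of the $X_\gamma$ with $\gamma\in\Sigma$, and it satisfies $[f]_\gamma=0$ for all $\gamma\in\Sigma$. By Proposition 2.1 (2) it vanishes. Thus
$$\Theta=\operatorname{Exp}(-zB)\,\mathcal P/\Pi(z),\tag{7}$$
and the last assertion of (ii) becomes
$$[\mathcal P]_\nu=\operatorname{Exp}\big((z-1)B\big).$$

On the other hand, Proposition 2.1 (3) can be written as
$$[\mathcal P]_\nu=\operatorname{Exp}\Big((1-z^{-1})\,\frac{rzq-(1-t)\sum_{\alpha>0}y_\alpha}{1-q}\Big).$$
Comparing the two expressions and cancelling $1-z^{-1}$, we obtain
$$zB=\frac{rzq-(1-t)\sum_{\alpha>0}y_\alpha}{1-q},\qquad
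\operatorname{Exp}(-zB)=(zq)_\infty^r\prod_{\alpha>0}\frac{(ty_\alpha)_\infty}{(y_\alpha)_\infty}.\tag{8}$$
Substitute this and the product formula for $\Pi(z)$ into (7). We find that $\Theta=H_\lambda$ in the symmetric case, and $\Theta=G_\eta$ in the nonsymmetric case. ∎

*Proof:* (of Theorems 1.1 and 1.2) By Theorem 1.3, the coefficient of $q^kt^p$ in $K_{\mu\lambda}$ is the multiplicity of $V_{\mu,k+p}$ in $L_\lambda^p$. The coefficient of $q^kt^pe^\gamma$ in $G_\eta$ is the multiplicity of $V_{\gamma,k}$ in $L^p_{\eta,\varepsilon}$. For fixed $(\gamma,k)$ the latter vanishes for all but finitely many $p$, since the weight spaces of $L$ are finite dimensional. ∎

We end with an application to sums of Cauchy type. Let $d_1,\dots,d_r$ be the degrees of $W$, and let $\rho^\vee$ be half the sum of the positive coroots. In the symmetric case write $N_\lambda=[P_\lambda]_\lambda$ and $\Psi_\lambda=P_\lambda/\Pi(z)$. For $m\ge3$ points $x_1,\dots,x_m$ of the torus, put
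$$I_m=\sum_\lambda\frac1{N_\lambda}\left(\frac{\prod_j(t^{d_j})_\infty}{P_\lambda(t^{\rho^\vee})}\right)^{m-2}\Psi_\lambda(x_1)\cdots\Psi_\lambda(x_m).$$
In type A this is the expression proposed in [GRRY] for the Macdonald index of a sphere with $m$ maximal punctures.

**5.1. Corollary.** *For every $R$, each summand of $I_m$ is a combination of the products $\chi_{\mu_1}(x_1)\cdots\chi_{\mu_m}(x_m)$ with coefficients in $\mathbb N[[q,t^{1/2}]]$.*

*Proof:* Write $A_\lambda=\operatorname{Exp}(-zB)$. By (8) and the relation between heights and degrees, $A_0=\prod_j(t^{d_j})_\infty$. The evaluation formula ([M3] Ch. 5) states that
$$P_\lambda(t^{\rho^\vee})=t^{-\langle\lambda,\rho^\vee\rangle}A_0/A_\lambda .$$
Since $H_\lambda=A_\lambda\Psi_\lambda$ and $N_\lambda=\operatorname{Exp}((z-1)B)$, the summand for $\lambda$ equals
$$t^{(m-2)\langle\lambda,\rho^\vee\rangle}\operatorname{Exp}(B+zB)\,H_\lambda(x_1)\cdots H_\lambda(x_m).$$
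By (8), both $B$ and $zB$ are power series in $q$ and $t$. Their coefficients are nonnegative because $B$ is a Hilbert series. The assertion now follows from Theorem 1.1. ∎
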